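\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\Ga}{\Gamma}\newcommand{\La}{\Lambda}\newcommand{\eps}{\epsilon}
\newcommand{\kk}{\Bbbk}\newcommand{\E}{\mathbb{E}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\bfa}{\mathbf{a}}\newcommand{\bfb}{\mathbf{b}}
\newcommand{\sh}{\mathsf{h}}\newcommand{\sF}{\mathsf{F}}
\newcommand{\cc}{\curvearrowright}

\begin{document}
\title{How generic is zero entropy?}
\author{Claude}
\date{Autonomous unpublished manuscript}
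\maketitle

\begin{abstract}
Bowen showed that the generic measure-preserving action of a countably infinite group has zero Rokhlin entropy. Here this is strengthened to all nonamenable subgroups at once, and the strengthening is shown to be sharp: there is a finitely generated group whose generic action has positive naive entropy on every infinite subgroup. In particular, zero naive entropy need not be generic. We also show that every nonabelian free group of finite rank has a weak equivalence class consisting of actions of infinite Rokhlin entropy. These results answer questions of Bowen and of Ab\'ert. The proofs use linearity testing, Dehn filling and the $f$-invariant.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Ga$ be a countably infinite group, and let $A(\Ga,X,\mu)$ be the Polish space of its measure-preserving actions on a nonatomic standard probability space. Rokhlin proved for $\Ga=\mathbb Z$, and Rudolph for amenable $\Ga$, that the generic element of this space has zero entropy. Bowen \cite{Bo16} proved the same for all $\Ga$, with Rokhlin entropy as the notion of entropy, and asked whether several stronger statements hold. This paper determines how far his theorem extends in three directions: to subgroups, to naive entropy and to weak equivalence classes.

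A partition that generates under a subgroup also generates under $\Ga$. So for nonamenable $\Ga$ our first result contains \cite[Theorems 1.1 and 1.2]{Bo16}.

\begin{thm}\label{thm:sub}
Let $\Ga$ be a countable group. The generic action in $A(\Ga,X,\mu)$ has the following property: its restriction to every nonamenable subgroup has generating partitions of arbitrarily small entropy, and hence zero Rokhlin entropy. Moreover, every probability-measure-preserving action of $\Ga$ is a factor of an action with this property.
\end{thm}

This is the easy part of the paper. It follows from Bowen's zero entropy extension of a Bernoulli shift by a soft argument, in the spirit of the work of Goldbring, Seward and Tucker-Drob \cite{GST} on existentially closed actions and their entropy. The main work is to show that one cannot go further.

\subsection{Strengthenings of zero entropy}

One would like to replace ``nonamenable'' by ``infinite'' in Theorem \ref{thm:sub}. One would also like to replace Rokhlin entropy by {\bf naive entropy}, which is the supremum over finite-entropy partitions $\cP$ of $\inf_F |F|^{-1}H(\cP^F)$, where $F$ ranges over nonempty finite subsets of $\Ga$. Bowen proved that zero naive entropy is generic when $\Ga$ has property MD or has an infinite residually finite amenable direct factor \cite[Theorem 1.3]{Bo16}. He asked whether it is generic for every group. Both hopes fail.

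\begin{thm}\label{thm:naive}
There are a finitely generated torsion-free nonamenable group $\Ga$ and an open dense subset of $A(\Ga,X,\mu)$ in which every action has a finite partition $\cP$ with
$$H_\mu(\cP^F)\ge |F|/12\quad\text{for all finite }F\subset\Ga.$$
So the generic action of $\Ga$ has infinite naive entropy, and it has positive Kolmogorov--Sinai entropy on every infinite amenable subgroup.
\end{thm}

For this group, then, the generic action has zero entropy on an infinite subgroup exactly when that subgroup is nonamenable. Bowen also listed five strengthenings of zero entropy \cite[\S 1.1]{Bo16} and asked whether they are equivalent. Disjointness from Bernoulli shifts and zero naive entropy are two of them, so the answer is no:

\begin{cor}\label{cor:five}
The group of Theorem \ref{thm:naive} has an essentially free ergodic action that is disjoint from all Bernoulli shifts and has infinite naive entropy.
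\end{cor}

Here is the idea. We make $\Ga$ act on a vector space $M$ over $\mathbb Z/2$, transitively on nonzero vectors and on planes, with vector stabilizers that have property (T). The linearity test of Blum, Luby and Rubinfeld \cite{BLR} then shows that every action near $\Ga\cc\widehat M$ factors onto it on a large invariant set. We also need a finite-dimensional $V\subset M$ whose translates are nearly independent. The group is built by alternating free extensions with Dehn fillings, as in constructions of sharply $2$-transitive groups \cite{RST,AG}. Along the way we maintain a dimension inequality of the kind used by Hrushovski \cite{Hr}.

\subsection{Weak containment}

Ab\'ert asked whether zero Rokhlin entropy is generic in each weak equivalence class. Bowen recorded the problem and answered it positively for the class of Bernoulli shifts \cite[\S 10]{Bo16}. In general the answer is negative.

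\begin{thm}\label{thm:weak}
Every free group of finite rank at least $2$ has an essentially free mixing action $\bfa$ with the following properties. For $1\le n\le\infty$, every action weakly equivalent to the direct power $\bfa^n$ has Rokhlin entropy at least $n\log 2$. Every action weakly equivalent to $\bfa$ factors onto $\bfa$.
\end{thm}

Rigidity under weak containment is known for strongly ergodic profinite and distal actions \cite{AE,IT}. Our action is a low-density parity-check code; the entropy theory of such codes is studied in \cite{ABS}. The proof adapts the overlap gap method of Gamarnik--Sudan \cite{GS} and Rahman--Vir\'ag \cite{RV}, with a path of Markov self-joinings in place of resampled independent labels.

Some questions are not settled here. I do not know whether disjointness from Bernoulli shifts is generic for every group, whether every infinite group has a free action of zero naive entropy, or whether Ab\'ert's question has a negative answer for every nonamenable sofic group.

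\subsection{Organization}
\S\ref{sec:prelim} fixes notation and \S\ref{sec:sub} proves Theorem \ref{thm:sub}. \S\ref{sec:robust} shows that certain algebraic actions survive perturbation. \S\ref{sec:lift} proves a lifting result for Dehn fillings, which \S\ref{sec:naive} uses to prove Theorem \ref{thm:naive} and Corollary \ref{cor:five}. \S\ref{sec:weak} proves Theorem \ref{thm:weak} and is independent of \S\S\ref{sec:sub}--\ref{sec:naive}.

\section{Preliminaries}\label{sec:prelim}

Actions on probability spaces are measure-preserving, and null sets are ignored. We write $\cP^T=\bigvee_{t\in T}t^{-1}\cP$, which is a sigma-algebra when $T$ is infinite. The {\bf Rokhlin entropy} of an action is the infimum of the Shannon entropies of its generating partitions, computed relative to the invariant sets if the action is not ergodic. The naive entropy of an action of a nonamenable group is $0$ or $\infty$ \cite[\S 7]{Bo16}.

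An action $\bfb$ is {\bf weakly contained} in $\bfa$ if the finite-dimensional distributions of every finite-valued process defined on $\bfb$ are limits of those of processes defined on $\bfa$. Two actions are {\bf weakly equivalent} if each is weakly contained in the other.

Logarithms are natural, and $\sh$ is the binary entropy function. The field with two elements is $\kk$, and $\F_r$ is the free group of rank $r$.

\begin{lem}\label{lem:small}
Let $\La\cc(X,\mu)$, and let $\cP_1\le\cP_2\le\cdots$ be finite partitions whose join is the Borel sigma-algebra $\cB_X$. Suppose that for all $n$ and $\eps>0$ there is $\cQ$ with $H(\cQ)<\eps$ and $H(\cP_n|\cQ^\La)<\eps$. Then there are generating partitions of arbitrarily small entropy.
\end{lem}

\begin{proof}
Choose $\cQ_n$ for $\cP_n$ and $\eps2^{-n}$, and put $\cQ=\bigvee_n\cQ_n$. Then $H(\cQ)<\eps$, and $H(\cP_m|\cQ^\La)\le\eps2^{-n}$ for all $n\ge m$.
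\end{proof}

\section{Zero entropy on subgroups}\label{sec:sub}

The first step uses the device of spanning an action by Bernoulli factors, which goes back to Smorodinsky and Thouvenot \cite{ST}.

\begin{lem}\label{lem:ext}
Let $\Ga\cc(X,\mu)$, let $\La\le\Ga$ be nonamenable and let $\eps>0$. Some extension of this $\Ga$-action has a partition $\cQ$ with $H(\cQ)<\eps$ and $\cB_X\subset\cQ^\La$.
\end{lem}

\begin{proof}
By \cite[Corollary 4.4]{Bo16}, there is an ergodic $\La$-action $Z$ of zero Rokhlin entropy that factors onto all Bernoulli shifts. Give $L=\kk^{\mathbb N}$ its Haar measure and choose an injective $\La$-equivariant map $\psi:X\to L^\La$. On $X\times L^\La$, both $(x,b)\mapsto b$ and $(x,b)\mapsto b+\psi(x)$ are factor maps onto $L^\La$, and together they determine $x$. Join a copy of $Z$ relatively independently over each of them in turn. The result is a $\La$-extension $(Y,\nu)$ of $X$ that is generated by two copies of $Z$. So $Y$ has a generating partition of entropy less than $\eps$.

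Disintegrate $\nu=\int\nu_x\,d\mu(x)$. Let $\tilde X$ consist of the pairs $(x,y)$, where $y:\Ga\to Y$ satisfies $y(\lambda\gamma)=\lambda y(\gamma)$ for $\lambda\in\La$. Give $x$ the law $\mu$. Given $x$, let the values $y(\gamma)$ on a transversal of $\La\backslash\Ga$ be independent with laws $\nu_{\gamma x}$. Then $g(x,y)=(gx,y(\cdot\,g))$ defines a $\Ga$-extension of $X$, and $(x,y)\mapsto y(1)$ is a $\La$-factor map onto $Y$ over $X$. Pull back the generating partition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Every nonamenable subgroup contains a finitely generated nonamenable subgroup, so it suffices to treat these countably many subgroups $\La$. Fix partitions $\cP_n$ as in Lemma \ref{lem:small}. Let $\cO(\La,n,\eps)$ be the set of actions for which some finite partition $\cQ$ and finite $T\subset\La$ satisfy $H(\cQ)<\eps$ and $H(\cP_n|\cQ^T)<\eps$. This set is open.

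It is also dense. Given an action, take its extension from Lemma \ref{lem:ext}. Identify the extension with $(X,\mu)$ so that each set in a large finite subalgebra containing $\cP_n$ corresponds to its own pullback. The resulting action is as close as we like to the given one, and it lies in $\cO(\La,n,\eps)$. Baire's theorem and Lemma \ref{lem:small} give the first statement.

For the second, apply Lemma \ref{lem:ext} repeatedly with $\eps\to0$, treating each $\La$ infinitely often. Then apply Lemma \ref{lem:small} to the inverse limit.
\end{proof}

\section{An action that survives perturbation}\label{sec:robust}

Let $\Ga$ act linearly on a countably infinite $\kk$-vector space $M$. It then acts on $\widehat M=\operatorname{Hom}(M,\kk)$, preserving Haar measure. A {\bf plane} is a $2$-dimensional subspace. We use the linearity test in the following form \cite{BLR,BCHKS}: if a $\kk$-valued function on a finite $\kk$-vector space fails to be additive on a fraction $\eta$ of all pairs, then it differs from some linear function on at most a fraction $\eta$ of the space.

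\begin{prop}\label{prop:robust}
Suppose that $\Ga$ is transitive on the nonzero vectors and on the planes of $M$, and that the stabilizer $K$ of a nonzero vector $v$ has property (T). Then every action in some open dense subset of $A(\Ga,X,\mu)$ has an invariant set of measure at least $1/4$ which, with the normalized measure, factors onto $\Ga\cc\widehat M$.
\end{prop}

\begin{proof}
Fix $s_1=1,s_2,s_3\in\Ga$ with $\sum s_iv=0$, and put $\eps=10^{-3}$. Let $\cO$ be the set of actions that admit a $K$-invariant function $f:X\to\kk$ with
$$\mu(f=1)>1/3,\qquad \mu\Big(\sum_if\circ s_i^{-1}\ne0\Big)<\eps.$$
By property (T), a $\kk$-valued function that is almost invariant under a Kazhdan set of $K$ is close to a $K$-invariant one. So $\cO$ is open. It is conjugacy invariant and contains a copy of $\widehat M$. Since $A(\Ga,X,\mu)$ has a dense conjugacy class \cite{GTW}, $\cO$ is dense.

Fix an action in $\cO$, and put $f_{gv}=f\circ g^{-1}$ and $f_0=0$. Transitivity on planes gives $\mu(f_u+f_w\ne f_{u+w})\le\eps$ for all $u,w\in M$. For a finite subspace $U\subset M$, let $\phi_U(\omega)$ be a linear function nearest to $u\mapsto f_u(\omega)$ on $U$. Its expected normalized distance from that function is at most $\eps$. Writing $u=w+(u+w)$ with $w$ uniform in $U$, we get $\mu(\phi_U(u)\ne f_u)\le3\eps$ for \emph{every} $u\in U$.

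Extend $\phi_U$ linearly to $M$ and let $U$ increase to $M$. Any limit point of the laws of $(\omega,\phi_U(\omega))$ is a measure $\lambda$ on $X\times\widehat M$, with first marginal $\mu$, such that
\begin{equation}\label{eq:close}
\lambda\{(\omega,\chi):\chi(u)\ne f_u(\omega)\}\le3\eps\quad\text{for all }u\in M.
\end{equation}
Every translate $g\lambda$ also satisfies \eqref{eq:close}. Sample $\chi$ and $\chi'$ from two translates, independently given $\omega$. They disagree at any given $u$ with probability at most $6\eps$. Distinct linear functions disagree on half of every large enough $U$, so $\Pr[\chi\ne\chi']\le12\eps$.

Let $\xi(\omega,\chi)$ be the mass of $\{\chi\}$ under the fiber measure of $\lambda$ over $\omega$. View $\xi$ as a vector in $L^2(\mu\times\text{counting measure})$ on the union of the translates of $\{\xi>0\}$; this set has countable fibers over $X$. We have shown that $\langle g\xi,g'\xi\rangle\ge1-12\eps$ for all $g,g'$. So the vector $\eta$ of least norm in the closed convex hull of $\Ga\xi$ is $\Ga$-invariant and has $\|\eta\|^2\ge1-12\eps$. By Fatou's lemma,
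$$\eta\ge0,\qquad\sum_\chi\eta(\omega,\chi)\le1,\qquad\int\sum_{\chi:\,\chi(v)\ne f(\omega)}\eta(\omega,\chi)\,d\mu(\omega)\le3\eps.$$
Let $X_0$ be the set of $\omega$ for which some $\chi=\phi(\omega)$ has $\eta(\omega,\chi)>1/2$. This $\chi$ is unique, so $X_0$ is invariant and $\phi$ is equivariant. Since $\|\eta\|^2\le\int\max_\chi\eta\,d\mu$, we have $\mu(X_0)\ge1-24\eps$. Also $\phi(\omega)(v)=f(\omega)$ on $X_0$, apart from a set of measure at most $6\eps$. Hence the invariant set $X_1=\{\omega\in X_0:\phi(\omega)\ne0\}$ has measure at least $1/3-30\eps>1/4$.

The law of $\phi$ on $X_1$ is invariant, so its Fourier transform is constant on $M\setminus\{0\}$. Averaging over large subspaces $U$ shows that this constant is the mass at $0$, which vanishes. So the law is Haar measure.
\end{proof}

\section{Lifting finite configurations through Dehn fillings}\label{sec:lift}

From here through \S\ref{sec:naive}, $K$ is a fixed infinite torsion-free hyperbolic group with property (T), such as a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$.

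\begin{defn}
A {\bf marked pair} $(G,P)$ is a group $G$ with a subgroup $P$ and elements $s_1=1,s_2,s_3,s_4$ that generate $G$ together with $P$. The cosets $gP$ are called {\bf points}. The graph $\cX(G,P)$ has vertex set $G\sqcup G/P$, with an edge $(g,i)$ from $g$ to $gs_iP$ for each $g$ and $i$. If $(g,i)$ and $(g',i')$ meet at a point, the {\bf angle} between them is $(gs_i)^{-1}g's_{i'}\in P$. The pair is {\bf hyperbolic} if $G$ is a torsion-free hyperbolic group and $P$ is infinite, quasiconvex and malnormal.
\end{defn}

For a hyperbolic pair, $G$ is hyperbolic relative to $P$ \cite{Bow}. The graph $\cX(G,P)$ is then hyperbolic, and it is {\bf fine}: each edge lies on only finitely many circuits of each length. Every nontrivial element of $G$ either fixes exactly one point or acts loxodromically.

Suppose that $P=K*\F_r$. For a retraction $\rho:P\to K$, put $\bar G=G/\langle\!\langle\ker\rho\rangle\!\rangle$. This section proves that finite pieces of $\cX(\bar G,K)$ lift to $\cX(G,P)$ after a small proportion is deleted, however large they are.

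\begin{prop}\label{prop:lift}
Let $(G,P)$ be a hyperbolic marked pair with $P=K*\F_r$, and let $\eps>0$. There is a retraction $\rho$ such that $K$ embeds in $\bar G$, the pair $(\bar G,K)$ is hyperbolic, and the following holds. For every finite $B\subset\bar G$ there are a subset $B'\subset B$ with $|B\setminus B'|\le\eps|B|$, a lift $\tilde b\in G$ of each $b\in B'$, and a lift $\tilde q\in G/P$ of each $q\in\bar G/K$, such that
$$\widetilde{bs_iK}=\tilde bs_iP\quad\text{for all }b\in B'\text{ and }1\le i\le4.$$
\end{prop}

We need two lemmas. The first is a variant of an argument of Bell and Fujiwara \cite{BF}.

\begin{lem}\label{lem:part}
Given $\delta$, $\eps>0$ and a function $\kappa$, there is $D$ with the following property. Suppose that a countable connected graph is $\delta$-hyperbolic, and that for all $n$ each edge lies on at most $\kappa(n)$ circuits of length at most $n$. Then there is a random partition of the vertices into classes of diameter at most $D$ that separates the ends of any given edge with probability at most $\eps$.
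\end{lem}

\begin{proof}
We may take $\delta$ to be an integer such that geodesic triangles are $\delta$-thin in the tripod sense. Put $L=\delta+1$. Fix a root $o$ and a spanning tree of geodesics from $o$, and put $|x|=d(o,x)$. Let $x_k$ be the ancestor of $x$ at level $k$, with $x_k=o$ for $k\le0$. Define $S(x,j,k)=\{y_k:d(x,y)\le j\}$.

We claim that $|S(x,j,k)|\le J:=1+12L^2\kappa(6L)$ whenever $k\le|x|-j-L$. We may assume $k\ge1$. If $d(x,y)\le j$, then $d(x_l,y_l)\le\delta$ for all $l\le k+L$. Follow geodesics from $x_{k+L}$ to $y_{k+L}$, down the tree to $y_{k-L}$, and on to $x_{k-L}$. This walk is above level $k$ before it reaches $y_k$ and below level $k$ afterwards. So it contains a simple path of length at most $4L$ from $x_{k+L}$ to $x_{k-L}$ through $y_k$. Hence either $y_k=x_k$, or $y_k$ lies on a circuit of length at most $6L$ that shares an edge with the tree path from $x_{k+L}$ to $x_{k-L}$. This proves the claim.

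Fix $m>L$, and choose $j$ and $a$ independently and uniformly in $\{1,\dots,m\}$. Let $k(x)$ be the largest integer $k\le|x|-2m$ with $k\equiv a \pmod m$. Partition the vertices according to the pair $(k(x),S(x,j,k(x)))$. The classes have diameter at most $8m$.

If $x$ and $y$ are adjacent, then $k(x)\ne k(y)$ with probability at most $1/m$. For $k=k(x)$, both $S(x,j,k)$ and $S(y,j,k)$ lie between $S(x,j-1,k)$ and $S(x,j+1,k)$. By the claim, these last two sets are equal for all but $2J$ values of $j$. So it suffices to take $m\ge(2J+1)/\eps$.
\end{proof}

\begin{lem}\label{lem:section}
Let $\Omega\subset P=K*\F_r$ and $\mathcal F\subset P\setminus\{1\}$ be finite, and let $\eps>0$. There are a retraction $\rho:P\to K$ with $\ker\rho\cap\mathcal F=\emptyset$ and a random map $\sigma:K\to P$ with $\rho\sigma=\mathrm{id}$, such that
$$\Pr[\sigma(k\rho(\omega))=\sigma(k)\omega]\ge1-\eps\quad\text{for all }k\in K,\ \omega\in\Omega.$$
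\end{lem}

\begin{proof}
By a union bound, we may assume that $\Omega$ consists of a finite generating set of $K$, a basis $p_1,\dots,p_r$ of $\F_r$, and their inverses. Apply Lemma \ref{lem:part} to the Cayley graph of $K$. Enlarge $D$ so that it also bounds the lengths of the $K$-syllables of the elements of $\mathcal F$.

Choose pairwise noncommensurable elements $g_1,\dots,g_r\in K$ whose maximal cyclic subgroups contain no nontrivial element of length at most $D$, and put $\rho(p_j)=g_j^N$. For large $N$, $\rho$ kills no nontrivial element whose $K$-syllables all have length at most $D$. Indeed, the images of such reduced words are uniform quasigeodesics \cite[Lemma 2.4]{Ol}.

Form a multigraph on the classes of the random partition, with one edge from the class of $k$ to the class of $k\rho(p_j)$ for each pair $(k,j)$. A cycle in it would spell a nontrivial element of $\ker\rho$ of the kind just excluded, so it is a forest. We can therefore define $\sigma$ class by class so that $\sigma(k\rho(p_j))=\sigma(k)p_j$ always, and $\sigma(k')=\sigma(k)k^{-1}k'$ whenever $k$ and $k'$ are in the same class.
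\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
We use three facts about Dehn fillings. Each holds whenever $\ker\rho$ misses a suitable finite subset of $P\setminus\{1\}$.
\begin{enumerate}
\item $K$ embeds in $\bar G$, the group $\bar G$ is hyperbolic relative to $K$, and $G\to\bar G$ is injective on any prescribed finite set \cite[Theorem 1.1]{Os07}.
\item $\operatorname{cd}\bar G\le\max\{\operatorname{cd}G,\operatorname{cd}P+1,\operatorname{cd}K\}$ \cite[Theorem A]{PS}. In particular, $\bar G$ is torsion-free.
\item The image in $\bar G$ of a fixed finite relative presentation of $G$ satisfies a linear relative isoperimetric inequality, with a constant independent of $\rho$ \cite[Lemma 5.3]{Os07} (compare \cite[Proposition 2.3]{AGM}).
\end{enumerate}
By (1) and (2), the pair $(\bar G,K)$ is hyperbolic. Put $\bar\cX=\cX(\bar G,K)$. This graph is uniformly quasi-isometric to the relative Cayley graph of $\bar G$, so by (3) it is $\delta$-hyperbolic with $\delta$ independent of $\rho$ (see \cite[\S 2.5]{Os06}).

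The nontrivial angles of a circuit in $\bar\cX$ are isolated components of a cycle of comparable length in the relative Cayley graph. By the proof of \cite[Lemma 2.7]{Os07}, their word lengths in the peripheral letters of the relators are at most the area of the cycle times the maximal length of a relator. So for each $n$ there is a finite set $\Omega_n\subset P$, independent of $\rho$, such that $\rho(\Omega_n)$ contains all angles of all circuits of length at most $n$. In particular, each edge lies on at most $(4|\Omega_n|)^n$ such circuits.

Lemma \ref{lem:part} with error $\eps/8$ now gives a constant $D$ independent of $\rho$. Put $n=2D+1$. Choose $\rho$ and $\sigma$ by Lemma \ref{lem:section}, for $\Omega_n$ and error $\eps/8n$. Take $\mathcal F$ large enough that (1)--(3) hold and $G\to\bar G$ is injective on products of at most $3n$ elements of $\Omega_n\cup\{s_i^{\pm1}\}$. Take the random partition of $\bar\cX$ to be independent of $\sigma$.

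Choose a representative $\gamma_q\in q$ for each point $q$ of $\bar\cX$, and put $\gamma_b=b$ for $b\in\bar G$. For an edge $e=(b,i)$ ending at $q$, define
$$k_e=\gamma_q^{-1}bs_i\in K,\qquad\theta(e)=s_i\sigma(k_e)^{-1}\in G.$$
Then $\theta(e)$ projects to $\gamma_b^{-1}\gamma_q$. For each class, choose a base vertex in it and a spanning tree of $\bar\cX$ made of geodesics from that vertex. Lift the elements $\gamma_x$ to $\tilde\gamma_x\in G$ so that
\begin{equation}\label{eq:edge}
\tilde\gamma_b\theta(e)=\tilde\gamma_q
\end{equation}
along the edges of this tree, and keep the lifts of the vertices in the class. Every vertex now has one lift.

Consider an edge $e$ with both ends in one class. Either it is in the tree of that class, or it closes with the tree a circuit of length at most $n$. In the second case, \eqref{eq:edge} holds for $e$ if the alternating product of $\theta^{\pm1}$ around the circuit is trivial. Where the circuit passes through a point along edges $e'=(b',i')$ and $e''=(b'',i'')$, the contribution to this product is
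$$s_{i'}\,\sigma(k_{e'})^{-1}\sigma(k_{e''})\,s_{i''}^{-1}.$$
The angle $k_{e'}^{-1}k_{e''}$ equals $\rho(\omega)$ for some $\omega\in\Omega_n$. So with probability at least $1-\eps/8$, all the middle factors lie in $\Omega_n$. The product is then a word of length at most $3n$ that is trivial in $\bar G$, and hence in $G$.

Thus each edge satisfies \eqref{eq:edge} with probability at least $1-\eps/4$. Let $B'$ consist of those $b\in B$ whose four edges all satisfy it. Then $\E|B\setminus B'|\le\eps|B|$. Fix an outcome with $|B\setminus B'|\le\eps|B|$, and put $\tilde b=\tilde\gamma_b$ and $\tilde q=\tilde\gamma_qP$.
\end{proof}

\section{Zero naive entropy is not always generic}\label{sec:naive}

This section builds a module to which Proposition \ref{prop:robust} applies. For a marked pair $(G,P)$, define the {\bf lines} $\ell_g$ and the module $M$ by
$$\ell_g=gs_1P+gs_2P+gs_3P\in\kk[G/P],\qquad M=M(G,P)=\kk[G/P]/\operatorname{span}\{\ell_g:g\in G\}.$$
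Let $v_i$ be the image of $s_iP$. Put $v=v_1$, $E_0=\operatorname{span}(v_1,v_2)$ and $V=\operatorname{span}(v_1,\dots,v_4)$. For $F\subset G$, write $FV=\sum_{g\in F}gV$. A {\bf dependency} on a set $A$ of points is an element of $\kk[A]$ that vanishes in $M$.

\begin{defn}
For $0<c\le1$, a marked pair is {\bf $c$-admissible} if:
\begin{enumerate}
\item[(a)] it is hyperbolic;
\item[(b)] the map $G/P\to M$ is injective and misses $0$;
\item[(c)] there is $C\ge1$ such that, for every finite set $A$ of points, all dependencies on $A$ lie in the span of a single set of at most $C|A|$ lines;
\item[(d)] $\dim FV\ge c|F|+2$ for every nonempty finite $F\subset G$.
\end{enumerate}
\end{defn}

When (b) holds, we identify points with their images in $M$.

\begin{lem}\label{lem:stab}
In an admissible pair, an element $g\ne1$ fixes at most one nonzero vector, and any such vector is a point. Hence planes have trivial setwise stabilizers.
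\end{lem}

\begin{proof}
Let $Z$ be the set of points fixed by $g$, so $|Z|\le1$. Suppose that $g$ fixes $m=\sum_{a\in A}a$, where $A$ is a finite set of points.

The distance from $A\setminus Z$ to $g^N(A\setminus Z)$ in $\cX(G,P)\setminus Z$ tends to infinity with $N$. This is clear if $g$ is loxodromic. Suppose that $Z=\{p\}$, and fix geodesics from $p$ to two points $a,a'\in A\setminus Z$, with first edges $e$ and $e'$. A bounded path from $a$ to $g^Na'$ that avoids $p$ puts $e$ and $g^Ne'$ on a common bounded circuit, unless they are equal. The edges $g^Ne'$ are distinct, so by fineness this happens for only finitely many $N$.

By (c), the dependency $\sum_{a\in A}(a+g^Na)$ is a sum of at most $2C|A|$ lines. Keep those that are joined to $A\setminus Z$ by a chain of these lines meeting outside $Z$. For large $N$, their sum agrees with $\sum_{a\in A}a$ outside $Z$. So $m\in\operatorname{span}Z$.

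Finally, if $g$ preserves a plane, then $g^6$ fixes it pointwise. So $g^6=1$, and $g=1$.
\end{proof}

We will use {\bf trees of spaces}. Put a vector space at each vertex and edge of a tree, with injections from each edge space into the spaces at its two ends. Take the direct sum of the vertex spaces modulo these identifications. By choosing complements, one sees that every vertex space embeds, and that the spans of the vertex spaces on the two sides of an edge meet exactly in the edge space. So the vertices whose spaces contain a given vector form a subtree.

\begin{lem}\label{lem:glue}
Let $(G,K)$ be $c$-admissible. Let $u_1=g_1v$ and $u_2=g_2v$ be distinct points whose span $E$ is not a translate of $E_0$. Then $G'=G*\langle t\rangle$ has a subgroup $P=K*\F_r$ such that $(G',P)$ is $c$-admissible and $ts_iP=g_iP$ for $i=1,2$.
\end{lem}

\begin{proof}
Put $u_3=u_1+u_2$ and $M=M(G,K)$. Let $M'$ be the quotient of $\kk G'\otimes_{\kk G}M$ by the submodule generated by the elements $t\otimes v_i-1\otimes u_i$, for $i=1,2$. This is a tree of spaces over the Bass--Serre tree $T$ of $G'$. The vertex $\gamma G$ carries $\gamma M$. The edge $\gamma$, which joins $\gamma G$ to $\gamma tG$, carries $\gamma E=\gamma tE_0$. Edge stabilizers are trivial.

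Let $P$ be the stabilizer of $v$ in $G'$. It contains $K$ and the elements $g_i^{-1}ts_i$, for $i=1,2$, so $(G',P)$ is a marked pair. The defining relations of $M'$ hold in $M(G',P)$ and conversely, so $M'=M(G',P)$. Property (b) follows.

\emph{Property (a).} The group $G'$ is torsion-free and hyperbolic. Let $T_v$ be the subtree of vertices whose spaces contain $v$. Since $M\cap G'v=Gv\cup Gu_3$, the quotient graph $P\backslash T_v$ has one vertex if $u_3\in Gv$ and two vertices otherwise. It has three edges, one for each $u_i$. One vertex group is $K$. The other, if present, is trivial by Lemma \ref{lem:stab}. So $P=K*\F_r$ with $r\in\{2,3\}$.

Reduced paths in $T_v$ are geodesics in $T$. So the normal form in $G'$ of an element of $P$ has at least one letter $t^{\pm1}$ for each letter from $\F_r$, and it contains each $K$-syllable in its own $G$-syllable, up to bounded factors on either side. As $K$ is undistorted in $G$, the subgroup $P$ is undistorted in $G'$, and hence quasiconvex.

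For malnormality, suppose that $g\in G'$ fixes two distinct points. If their subtrees are disjoint, then $g$ fixes the path between them, so $g=1$. Otherwise $g$ preserves the intersection of the subtrees, which consists of the vertices whose spaces contain a certain plane. By Lemma \ref{lem:stab} and the hypothesis on $E$, distinct edges at a vertex carry distinct planes. So the intersection has at most one edge. Hence $g$ fixes a vertex together with two nonzero vectors in its space, and $g=1$ by Lemma \ref{lem:stab}.

\emph{Property (c).} Let $A\subset G'v$ be finite. Assign to each $a\in A$ a vertex $\tau(a)=\gamma G$ with $a\in\gamma Gv$. In the subtree spanned by $\tau(A)$, call a vertex \emph{special} if it is in $\tau(A)$ or is a branch vertex. The degrees $\deg y$ of the special vertices in this subtree sum to at most $4|A|$.

Consider a dependency on $A$. For each edge $e$ of the subtree, let $m_e\in M'$ be the sum of the terms assigned to one side of $e$. It equals the sum of the terms on the other side, so it lies in the edge space. Thus $m_e$ is $0$ or a point of $G'v$. It is constant along the path between two consecutive special vertices. So the dependency is a sum over the special vertices $y$ of local dependencies, each consisting of the terms assigned to $y$ and the nonzero $m_e$ with $e$ incident to $y$.

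Let $y=\gamma G$. A term $m_e$ at $y$ that is not in $\gamma Gv$ has the form $\gamma'u_3$, where $e$ is the edge $\gamma'\in\gamma G$. Replace it by $\gamma'u_1+\gamma'u_2$, using the line $\ell_{\gamma't}$. What remains is a dependency in $\gamma M$ on a set of at most $|\tau^{-1}(y)|+3\deg y$ points of $\gamma Gv$, and this set depends only on $A$. So $(13C+4)|A|$ lines suffice.

\emph{Property (d).} Split $F$ into its nonempty intersections $F_1,\dots,F_m$ with left cosets of $G$, ordered by distance from a root of $T$. For $j>1$, the space $F_jV$ meets the span of its predecessors inside the plane carried by the edge towards the root. Hence
$$\dim FV\ge\sum_j(c|F_j|+2)-2(m-1)=c|F|+2.\qedhere$$
\end{proof}

\begin{lem}\label{lem:start}
Let $G_0$ be the free product of $K$ and the free group on $s_2,s_3,s_4$. Then $(G_0,K)$ is $1$-admissible.
\end{lem}

\begin{proof}
Property (a) is clear. The graph $\cX(G_0,K)$ is a tree, and $M$ is a tree of spaces over it. Points and edges carry $1$-dimensional spaces. The vertex $g$ carries the $3$-dimensional space spanned by its four neighbors modulo $\ell_g$. The four edge spaces at $g$ are distinct, which gives (b). The argument for (c) in Lemma \ref{lem:glue} applies, and needs at most one line for each special vertex. Ordering $F$ by distance from a root gives $\dim FV\ge3+2(|F|-1)$, which implies (d).
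\end{proof}

\begin{lem}\label{lem:fill}
Let $(G,P)$ be $c$-admissible with $P=K*\F_r$, and let $0<c'<c$. For some retraction $\rho:P\to K$, the pair $(\bar G,K)$ is $c'$-admissible.
\end{lem}

\begin{proof}
Let $C$ be the constant in (c) for $(G,P)$. Apply Proposition \ref{prop:lift} with $\eps(1+8C)\le(c-c')/2$. This gives (a). For each finite $B\subset\bar G$, the map $q\mapsto\tilde q$ extends to a linear section of $\kk[G/P]\to\kk[\bar G/K]$ that sends $\ell_b$ to $\ell_{\tilde b}$ for all $b\in B'$.

\emph{Property (c).} Given $A$, choose $B\subset\bar G$ of least size such that the span of its lines contains all dependencies on $A$. Let $A^+$ consist of $A$ and the points on the lines of $B\setminus B'$. Every dependency on $A$ is a sum of lines of $B\setminus B'$ and of a combination of lines of $B'$ supported on $A^+$. Such combinations lift to dependencies on the lift of $A^+$, and these lie in the span of at most $C|A^+|$ lines. Project these lines to $\bar G$. Minimality gives
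$$|B|\le\eps|B|+C(|A|+3\eps|B|),$$
so $|B|\le2C|A|$.

\emph{Property (b).} If $|A|\le2$, then $\eps|B|\le4C\eps<1$, so $B'=B$. Every dependency on $A$ then lifts to a dependency on at most two points, and so it is zero.

\emph{Property (d).} Given $F$, choose a set $B_0$ of at most $8C|F|$ elements such that the span of its lines contains all dependencies on $\{gs_iK:g\in F,\ 1\le i\le4\}$. Lift $B=B_0\cup F$. Put $N=|B\setminus B'|$, so that $N\le(c-c')|F|/2$. Put $F'=F\cap B'$ and $A'=\{gs_iK:g\in F',\ 1\le i\le 4\}$. Among the dependencies on $A'$, those in the span of the lines of $B'$ have codimension at most $N$. They lift injectively to dependencies on the lift of $A'$. Therefore, with $\tilde F'$ the lift of $F'$,
$$\dim FV\ge\dim\tilde F'V-N\ge c(|F|-N)+2-N\ge c'|F|+2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:naive}]
Fix $1=c_0>c_1>\cdots>1/2$ and enumerate the pairs of elements of $G_0$. We construct successive quotients $G_n$ of $G_0$ such that $(G_n,K)$ is $c_n$-admissible. Let $(g_1,g_2)$ be the $n$-th pair. If $g_1v=g_2v$ in $M(G_n,K)$, or if these vectors span a translate of $E_0$, put $G_{n+1}=G_n$. Otherwise apply Lemma \ref{lem:glue} and then Lemma \ref{lem:fill}. The resulting group $G_{n+1}$ is generated by $K$ and the $s_i$, so it is a quotient of $G_n$. In its module, $g_1v$ and $g_2v$ span $tE_0$.

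Let $\Ga$ be the direct limit of the groups $G_n$. It is finitely generated and torsion-free, and it contains $K$, so it is nonamenable. The module $M=M(\Ga,K)$ is the direct limit of the modules $M(G_n,K)$. Every relation in $\Ga$ or in $M$ holds at a finite stage. So $v$ is nonzero with stabilizer $K$, and $\dim FV\ge|F|/2$ for every finite $F\subset\Ga$.

Any two distinct points of $M$ span a translate of $E_0$, so their sum is a point. Since the points span $M$, every nonzero vector is a point. Thus $\Ga$ is transitive on nonzero vectors and on planes.

Take an action in the open dense set of Proposition \ref{prop:robust}, with factor map $\phi:X_1\to\widehat M$. Let $\cP$ have $X\setminus X_1$ as one part, and let it divide $X_1$ according to the restriction of $\phi(\omega)$ to $V$. On $X_1$, the partition $\cP^F$ records the restriction of $\phi(\omega)$ to $F^{-1}V$, which is uniformly distributed. Hence
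$$H_\mu(\cP^F)\ge\tfrac14\cdot\tfrac12|F|\log2\ge|F|/12.$$
So the naive entropy is positive, and therefore infinite. Taking $F$ to be a F\o lner set of an infinite amenable subgroup gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:five}]
Consider $\Ga\cc\widehat M$. It is ergodic because $M\setminus\{0\}$ is a single infinite orbit. It has infinite naive entropy by the estimate above. By Lemma \ref{lem:stab} applied at finite stages, an element $g\ne1$ fixes at most one nonzero vector. So $(g-1)M$ is infinite, and the action is essentially free.

The character $(-1)^{\chi(v)}$ is $K$-invariant, and $K$ acts ergodically on every Bernoulli shift over $\Ga$. So in any joining with a Bernoulli shift, this character has conditional expectation zero given the shift. Its translates span $L^2_0(\widehat M)$, so the joining is the product joining.
\end{proof}

\section{Weak containment}\label{sec:weak}

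Now let $\Ga$ be a free group of finite rank at least $2$. Put $d=40$ and $k=2d$. By \cite[Theorem 6.14 and Proposition 4.33]{DGO}, $\Ga$ has a malnormal free subgroup $\La$ of rank $k$. Write a basis of $\La$ as $a_{ji}$, where $j\in\{1,2\}$ and $1\le i\le d$. Let $\bfa$ be the shift action, with Haar measure, on the compact group
$$\Big\{(x^1,x^2)\in(\kk^2)^\Ga:\ \sum_{j,i}x^j(ga_{ji})=0\text{ for all }g\in\Ga\Big\}.$$
For finite $n$, the action $\bfa^n$ is obtained by letting $x^j$ take values in $\kk^n$.

Join the {\bf check} $g$ to the $k$ {\bf variables} $(ga_{ji},j)$. Since the $a_{ji}$ are free, this graph is a forest. So a sum of $N$ distinct checks involves at least $(k-2)N$ variables. Suppose that $g\ne1$ fixes a character $m$, written as a sum of variables. Then $m+g^Nm$ is a sum of boundedly many checks. For large $N$, no connected family of these checks meets both supports, so $m$ is trivial. Thus $\Ga$ acts freely on the nontrivial characters. It follows that $\bfa^n$ is essentially free and mixing, and that it has spectral gap.

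We recall Bowen's $f$-invariant. For an action of a free group with finite basis $\mathcal S$, put $\sF(\cP)=H(\cP)-\sum_{s\in \mathcal S}I(\cP;s\cP)$. Let $f(\cP)$ be the infimum of $\sF(\cP^B)$ over the balls $B$ centered at the identity. Then $f(\cP)\le\sF(\cP)$, and the following hold for partitions of finite entropy.
\begin{enumerate}
\item $f(\cP)$ depends only on the factor generated by $\cP$ \cite{Bo10a}.
\item $f(\cP)=\sF(\cP)$ if $\cP$ defines a Markov chain on the Cayley tree \cite{Bo10b}.
\item $f(\cP\vee\cR)\le f(\cP)+H(\cR)$, by the Abramov--Rohlin formula \cite[Theorem 1.3]{Bo10b}.
\item $f$ is additive on exact sequences of actions by automorphisms on compact totally disconnected groups, provided that all three actions have finite-entropy generating partitions \cite{BG}.
\end{enumerate}
The checks are linearly independent, so they define a surjection $(\kk^{2n})^\Ga\to(\kk^n)^\Ga$ with kernel $\bfa^n$. By (4), $f(\bfa^n)=n\log2$.

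The next lemma estimates how much entropy a parity constraint removes.

\begin{lem}\label{lem:parity}
Let $(\xi_i,z_i)_{i\le k}$ be finite-valued random variables with $z_i\in\kk$ and $\sum z_i=0$. Suppose that for $i\ne i'$, the correlation between a function of $\xi_i$ and a function of $\xi_{i'}$ is at most $1/(k-1)$. Put $S=\sum_iH(z_i|\xi_i)$ and $\Delta=S-H(z|\xi)$, where $z=(z_i)$ and $\xi=(\xi_i)$. If $S\le1$, then $S\le34\Delta$.
\end{lem}

\begin{proof}
Let $e_i$ indicate that $z_i$ differs from its most likely value given $\xi_i$. Put $p_i=\E[e_i|\xi_i]\le1/2$ and $W=\sum p_i$. Then $\E W\le\sum\E\,\sh(p_i)=S\le1$. The correlation bound gives
$$\E W^2\le(\E W)^2+2\sum\operatorname{Var}p_i\le2\E W.$$
Let $Q$ be the product of the Bernoulli$(p_i)$ laws. Then $\Delta$ is the expected Kullback--Leibler divergence, with respect to $Q$, of the law of $e=(e_i)$ given $\xi$. That law is supported on one parity class, and this class has $Q$-measure at most $(1+\exp(-2W))/2$. By the Cauchy--Schwarz inequality,
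$$\Delta\ge\E\,\frac{1-\exp(-2W)}2\ge\E\,\frac W{1+2W}\ge\frac{(\E W)^2}{\E W+2\E W^2}\ge\frac{\E W}5.$$

Next put $\lambda_i=(kp_i)^{-1/2}$, omitting any index with $p_i=0$. The $Q$-integral of $\prod\lambda_i^{e_i}$ over either parity class is at most
$$\cosh\Big(\sum\lambda_ip_i\Big)\le\cosh\sqrt W\le\exp(W/2).$$
So the variational formula for divergence gives $\Delta\ge\frac12\sum\E[p_i\log(1/kp_i)]-\frac12\E W$. Since $\sh(p)\le p\log(1/p)+p$, we conclude that
$$S\le2\Delta+(2+\log k)\E W\le(12+5\log80)\Delta\le34\Delta.\qedhere$$
\end{proof}

\begin{defn}
A {\bf candidate} on a $\Ga$-action is a pair $y=(y^1,y^2)$ of $\kk$-valued functions. Write $y^j(g)=y^j\circ g^{-1}$. The {\bf defect} of $y$ is $\Pr[\sum_{j,i}y^j(a_{ji})\ne0]$. A candidate on $\bfa^n$ is {\bf affine} if $y^j=\ell(x^j(1))+\beta_j$ for one linear map $\ell:\kk^n\to\kk$ and constants $\beta_1,\beta_2$.
\end{defn}

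\begin{prop}\label{prop:rigid}
For every $\eps>0$ there is $\delta>0$ such that, for all finite $n$, every candidate on $\bfa^n$ with defect less than $\delta$ agrees with an affine candidate outside a set of measure less than $\eps$.
\end{prop}

\begin{proof}
The restrictions of $x$ to the left cosets of $\La$ are independent. By malnormality, $\La$ permutes the cosets other than $\La$ freely. So as a $\La$-action, $\bfa^n$ is the product of $x|_\La$ and a Bernoulli shift. From now on we work over $\La$. By approximation, we may assume that $y=y(x,l)$ depends on finitely many coordinates of $x$ and of an independent finite-valued iid process $l$.

\emph{A path of joinings.} For $0\le t<\infty$, let $\nu_t$ be the law of the sum of a Poisson$(t)$ number of independent uniform weight-two vectors in $\kk^k$. Let $\nu_\infty$ be the limit, which is uniform on the vectors of even weight. With $\tau=4t/k$, two coordinates of $\nu_t$ have correlation
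$$\frac{\exp(2\tau/(k-1))-1}{\exp(2\tau)-1}\in\Big[0,\frac1{k-1}\Big].$$
Let $c$ be the $\kk^n$-valued Markov field on the forest of checks and variables that has law $\nu_t^{\otimes n}$ around each check. Take it to be independent of $(x,l)$. Obtain $l'$ from $l$ by resampling each coordinate with probability $1-\exp(-t)$. Then $(x+c,l')$ has the same law as $(x,l)$. The two are equal at $t=0$ and independent at $t=\infty$. Define
$$z=y(x,l)+y(x+c,l'),\qquad\xi^j=(x^j,c^j),\qquad u_j=H(z^j(1)|\xi^j(1)).$$
Let $\vec z$ and $\vec\xi$ list the values of $z$ and $\xi$ at the $k$ neighbors of the check $1$. The entries of $\vec\xi$ satisfy the correlation hypothesis of Lemma \ref{lem:parity}, as one sees by expanding functions in a product orthonormal basis. Put $S=d(u_1+u_2)$ and $\Delta=S-H(\vec z|\vec\xi)$. The function $S(t)$ is continuous on $[0,\infty]$, and $S(0)=0$.

\emph{An entropy inequality.} Let $Y(g)$ record $\xi^1(g)$, $\xi^2(g)$, $(l(g),l'(g))$ and the values of $\xi$ around the check $g$. These four pieces are independent, since the two variables and the check at $g$ lie in different components of the forest. The two sides of the Cayley edge from $g$ to $ga_{ji}$ are independent given their shared variable $\xi^j(ga_{ji})$. So $Y$ is a Markov chain. Writing $\xi^j,z^j,l,l'$ for the values at the identity, we have
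$$f(Y)=\sF(Y)=H(l,l')+H(\vec\xi)-(d-1)\sum_jH(\xi^j).$$
Define $Y^+$ in the same way, with $(\xi^j,z^j)$ in place of $\xi^j$. It generates the same factor as $Y$, so
$$f(Y)\le\sF(Y^+)\le H(l,l')+H(\vec\xi,\vec z)-(d-1)\sum_jH(\xi^j,z^j).$$
Subtracting gives $H(\vec z|\vec\xi)\ge(d-1)(u_1+u_2)$. That is, $\Delta\le S/40$.

\emph{The gap.} Put $\theta=\sh(2\delta)$, with $\delta$ so small that $460\theta<1/2$. We can make $\vec z$ even by changing its last entry on an event of probability at most $2\delta$. This changes $S$ by at most $\theta$ and $\Delta$ by at most $2\theta$. So whenever $S\le1/2$, Lemma \ref{lem:parity} gives
$$S-\theta\le34(S/40+2\theta),$$
which means $S\le460\theta$. By continuity, $S(t)\le460\theta$ for all $t$. At $t=\infty$, conditioning on $(x+c,l')$ shows that
$$H(y^j|x^j(1))\le u_j\le12\theta.$$
So there are maps $\phi_j:\kk^n\to\kk$ with $\Pr[y^j\ne\phi_j(x^j(1))]\le12\theta$.

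\emph{Linearity.} The candidate given by $(\phi_1,\phi_2)$ has defect at most $\delta'=\delta+12k\theta$. Let $\hat\phi_j$ be the Fourier transform of $(-1)^{\phi_j}$. The values of $x$ around a check are uniform subject to having sum zero. Hence
$$1-2\delta'\le\sum_\ell\hat\phi_1(\ell)^d\hat\phi_2(\ell)^d\le\max_\ell|\hat\phi_1(\ell)\hat\phi_2(\ell)|.$$
For a maximizing $\ell$, each $\phi_j$ agrees with $\ell$ or with $\ell+1$ outside a set of measure at most $\delta'$. Both $\theta$ and $\delta'$ tend to $0$ with $\delta$, independently of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Let $\bfb$ be weakly equivalent to $\bfa^n$. It is ergodic because $\bfa^n$ has spectral gap. Let $\cQ$ be a generating partition of $\bfb$ with finite entropy, and let $m\le n$ be finite. We show that $H(\cQ)\ge m\log2$. Fix a small $\eps>0$ and take $\delta$ from Proposition \ref{prop:rigid}.

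Since $\bfb$ weakly contains $\bfa^m$, it has candidates $y_1,\dots,y_m$ of defect less than $\delta$ such that the law of $(y_1^1,\dots,y_m^1)$ is within $\eps$ of uniform in total variation. For some finite coarsening $\cQ_0$ of $\cQ$ and some finite $T\subset\Ga$, we have
$$H(y_1,\dots,y_m|\cQ_0^T)<\eps,\qquad H(\cQ_0)<H(\cQ)+\eps.$$
These are all open conditions on finite-dimensional distributions, and $\bfa^n$ weakly contains $\bfb$. So we may regard $y_1,\dots,y_m$ and $\cQ_0$ as defined on $\bfa^N$ for some finite $N$.

By Proposition \ref{prop:rigid}, each $y_i$ is $\eps$-close to an affine candidate, with linear part $\ell_i$. For small $\eps$, near-uniformity forces $\ell_1,\dots,\ell_m$ to be linearly independent. After a linear change of coordinates in $\kk^N$, they are the first $m$ coordinate functions. Let $\cP'$ and $\cP''$ be the canonical generating partitions of the factors in $\bfa^N=\bfa^m\times\bfa^{N-m}$. Then
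$$H(\cP'|\cQ_0^\Ga)\le\eta:=\eps+2m\,\sh(\eps).$$
By Seward's subadditivity of outer Rokhlin entropy, in the form of \cite[Lemma 3.2]{Bo16}, there is a partition $\cR$ with $\cP'\subset\cR^\Ga$ and $H(\cR)\le H(\cQ_0)+2\eta$. Facts (1) and (3) give
$$N\log2=f(\cP''\vee\cR)\le(N-m)\log2+H(\cQ)+\eps+2\eta.$$
Letting $\eps\to0$ proves the entropy bound.

Now let $n=1$. Choose a sequence of candidates on $\bfb$ whose processes converge in distribution to the Haar measure of $\bfa$. Any nine of them with defect less than $\delta$ can be jointly approximated on $\bfa$, where there are only eight affine candidates. So two of the nine agree outside a set of measure $3\eps$. The sequence is therefore totally bounded, and a subsequence converges in measure. The process defined by the limit is a factor map from $\bfb$ onto $\bfa$.
\end{proof}

Ab\'ert's question is phrased in \cite{Bo16} in terms of the weak* closure $W(\bfa)$ of the factor measures of $\bfa$. The measures in $W(\bfa)$ that are weakly equivalent to $\bfa$ form a $G_\delta$ set, which is dense by \cite[Lemma 6.1]{Bo16}. So the generic measure in $W(\bfa)$ has positive Rokhlin entropy. In the same way, the generic measure in $W(\bfa^\infty)$ has infinite Rokhlin entropy.

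\end{document}
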